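\documentclass[11pt]{llncs}
\usepackage{amsmath,amssymb}
\usepackage{times}
\newtheorem{open}{Open Problem}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\let\oldendproof\endproof
\def\endproof{\qed\oldendproof}

\begin{document}

\title{Flipping and Filling Flat-Faced Cubical Meshes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We study meshes whose cells are convex and have flat faces. The quadrilateral meshes of a polygon with $h$ holes, if there are any, form exactly $2^{h+1}$ classes under flips. A polyhedron with convex quadrilateral faces has a hexahedral mesh of this kind whenever it has a topological one. Its hexahedral meshes then form uncountably many classes under flips.

\medskip
{\bf Keywords:} geometric meshes, cubical flips, flip graph connectivity, bicuboid.
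\end{abstract}

\section{Introduction}

In this paper we study cubical flips for {\em geometric} meshes, in which every cell is a convex polytope. Bern, Eppstein, and Erickson~\cite{BEE} catalogued these flips. Their main theorem says that the {\em topological} quad meshes of a simply connected domain, whose cells may be curved, fall into exactly two classes under flipping. The topological theory has since been completed. Funar~\cite{Fun} treated all compact surfaces, and Korablev~\cite{Kor} recently considered flips together with a nonlocal subdivision move. Adiprasito and Liu~\cite{AL} showed that, in any dimension, two cubulations of a manifold are related by flips exactly when their dual hypersurfaces are cobordant; for the $3$-sphere this leaves eight classes. None of these results keeps the cells convex. The closest geometric result we know is that of Schwartz and Ziegler~\cite{SZ}, who showed that the flip graph of geometric hex meshes has at least two components.

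Existence has a similar history. Thurston~\cite{Thu} and Mitchell~\cite{Mit} filled every even quad mesh of the sphere with topological hexes, Eppstein~\cite{Epp} did so with linearly many, and Erickson~\cite{Eri} characterized the domains of arbitrary topology that have topological hex meshes. The explicit constructions of~\cite{CS,VPR} do not provide flat faces. Whether flat faces can always be achieved is asked in~\cite{BEE,Epp,SZ}, and in~\cite{BEE} the authors suspect that they cannot, even for a ten-sided solid called the warped bicuboid.

We prove three theorems. First, the geometric quad flip graph of a meshable polygon with $h$ holes has exactly $2^{h+1}$ components, which we describe (Theorem~\ref{thm:quad}). This extends the main theorem of~\cite{BEE} to geometric meshes of all polygons, and answers Open Problem~5 of that paper. Second, every domain with a topological hex mesh has a geometric one, of size within a constant factor of optimal (Theorem~\ref{thm:hex}). In particular, every bicuboid can be meshed. Third, we use this construction to show that the natural three-dimensional analogue of Theorem~\ref{thm:quad} is false: the geometric hex flip graph of every meshable domain has continuum many components (Theorem~\ref{thm:many}). This answers the geometric half of Open Problem~6 of~\cite{BEE}.

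\section{Definitions}

A {\em quad} is a strictly convex planar quadrilateral, and a {\em hex} is a convex polytope combinatorially equivalent to a cube. A {\em polygon} is a compact connected planar region bounded by disjoint simple polygonal cycles; we allow vertices of angle $\pi$. A {\em quad surface mesh} is a closed embedded surface in $\Real^3$, not necessarily connected, made of quads that meet edge to edge; adjacent quads may be coplanar. A {\em domain} is a compact connected region bounded by a quad surface mesh. A region is {\em star-shaped} about an interior point if every ray from that point meets the boundary exactly once.

A {\em geometric mesh} of a polygon or domain is a subdivision into finitely many quads or hexes, any two of which are disjoint or meet in a common face, that does not subdivide the given boundary. A {\em topological mesh} is defined in the same way, with curved cells allowed. Meshes are geometric unless we say otherwise. Meshes of regions that meet along common boundary cells combine to form a mesh of the union. The {\em parity} of a mesh is its number of cells modulo two.

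Divide the facets of a $(d+1)$-cube into two sets, each forming a topological disk. A {\em flip} in a $d$-dimensional mesh replaces a submesh isomorphic to one set by a submesh isomorphic to the other, with the same boundary. For $d=2$ it exchanges one quad for five, two for four, or three for three (in two ways). The {\em geometric flip graph} has a vertex for each geometric mesh and an edge for each flip between two such meshes; a flip does not move the vertices that it retains. We write $M\sim M'$ if $M$ and $M'$ lie in the same component.

Our planar proof uses two published results.

\begin{proposition}[{\cite[Theorem~5]{BEE}}]\label{prop:bee}
Two topological quad meshes of a disk with the same boundary and the same parity are connected by flips through topological meshes.
\end{proposition}

\begin{proposition}[Tutte~\cite{Tut}; see~\cite{GGT} for general weights]\label{prop:tutte}
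Place the outer cycle of a $3$-connected plane graph on a strictly convex polygon, and require each other vertex to be a convex combination of its neighbors, with prescribed positive weights. These equations have a unique solution, which is an embedding with strictly convex faces.
\end{proposition}

Recall that a plane graph is $3$-connected if its faces, including the outer one, are bounded by simple cycles and any two of them meet in an edge, a vertex, or not at all.

\section{Pillowing and Sliding}

We begin with a supply of planar meshes.

\begin{lemma}\label{lem:fill}
A convex polygon with an even number $k$ of vertices has meshes of both parities with $O(k)$ quads.
\end{lemma}

\begin{proof}
Draw a small circle about an interior point, and add a vertex where it crosses the segment from that point to each polygon vertex. This gives a ring of $k$ quads around a strictly convex $k$-gon, which we cut into quads by diagonals. For $k=4$ we obtain five quads. To change parity, split one quad along a diagonal, add a vertex at the midpoint of the diagonal, and mesh each half with five quads.
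\end{proof}

Next we need a geometric form of the familiar pillowing operation. Let $D$ be a set of quads of a mesh $M$ whose union is a disk. An {\em inward field} for $D$ assigns a vector $u_x$ to each vertex $x$ of $D$ so that, at both ends of each boundary edge of $D$, the vector points strictly to the side of that edge on which $D$ lies. The inward fields form a nonempty convex set. For small $\eps>0$, replace $D$ by a copy with vertices $x+\eps u_x$, and join this copy to the old boundary of $D$ by a ring of thin quads. The thin quads are strictly convex, since their long sides are nearly parallel and their short sides are transverse to these. Call the resulting mesh $M(D,\eps u)$, and put $M(\emptyset,\eps u)=M$.

A {\em shelling} of $D$ is a sequence $\emptyset=D_0\subset D_1\subset\dots\subset D_k=D$ in which each $D_{i+1}$ is a disk formed by adding one quad to $D_i$; for $i>0$ this quad meets $D_i$ in a path of one, two, or three edges. It is well known that every subdivided two-dimensional disk has a shelling.

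\begin{lemma}\label{lem:step}
There is a field that is inward for both $D_i$ and $D_{i+1}$. For any such field $u$ and all small $\eps$, the meshes $M(D_i,\eps u)$ and $M(D_{i+1},\eps u)$ differ by a flip.
\end{lemma}

\begin{proof}
Let $q$ be the added quad. The two disks impose competing conditions only at the ends of the path $q\cap D_i$. At such a vertex, measure angles from the boundary edge common to both disks, so that $D_i$ occupies $[0,\theta]$ and $q$ occupies $[\theta,\theta+\varphi]$. The directions inward for both disks are those strictly between $\max(0,\theta+\varphi-\pi)$ and $\min(\pi,\theta)$. This interval is nonempty because $\varphi<\pi$ and $\theta+\varphi<2\pi$.

The quad $q$, its displaced copy, and the four thin quads along its edges have the incidences of the faces of a cube. The first mesh contains $q$ and the thin quads along $q\cap D_i$, the second contains the remaining faces of this cube, and otherwise the meshes agree.
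\end{proof}

Although flips never move a vertex, they can simulate any continuous motion.

\begin{lemma}\label{lem:slide}
Suppose the interior vertices of a quad mesh move continuously, and it remains a geometric mesh throughout. Then the initial and final meshes are connected by flips.
\end{lemma}

\begin{proof}
Let $v$ be an interior vertex of a mesh $M$, and let $D$ be the set of quads around it. Choose a vector $u_v$ parallel to no edge at $v$. Shell $D$ by starting with the quad into which $u_v$ points, working around $v$ in both directions, and ending with the quad into which $-u_v$ points. For each $D_i$ with $v$ on its boundary, the two boundary edges at $v$ lie on opposite sides of the line through $u_v$, so $u_v$ is inward. Every other vertex of $D$ belongs to at most two of its quads, so the preceding proof supplies a vector there that is inward for all the $D_i$. By Lemma~\ref{lem:step}, a sequence of flips leads from $M$ to $M(D,\eps u)$, and its last flip deletes $v$.

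Strict convexity is an open condition. Hence the same flips, with the same positions for the new vertices, apply to every sufficiently small perturbation of $M$, and the result does not depend on the position of $v$. So two small perturbations of $M$ that differ only at $v$ are connected by flips. Moving one vertex at a time, we see that all small perturbations of $M$ lie in the component of $M$. The component is therefore locally constant, and so constant, during the motion.
\end{proof}

\begin{lemma}\label{lem:ring}
If $M$ is a mesh of a polygon without holes and $u$ is an inward field for all of $M$, then $M\sim M(M,\eps u)$ for small $\eps$.
\end{lemma}

\begin{proof}
Follow a shelling of $M$. Use Lemma~\ref{lem:step} to add each quad, and between these steps use Lemma~\ref{lem:slide} to interpolate linearly from one inward field for the current disk to the next. By compactness, one small $\eps$ serves for all these fields.
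\end{proof}

\section{Connectivity}

A topological flip sequence need not be realizable, since its meshes may not fit into the given polygon and its flips may not occur in convex regions. For star-shaped polygons we can overcome both difficulties.

\begin{lemma}\label{lem:star}
Two meshes of a star-shaped polygon with the same parity are connected by flips.
\end{lemma}

\begin{proof}
Let the polygon be star-shaped about $c$. Apply Lemma~\ref{lem:ring} twice to each mesh, with $u_x=c-x$, to obtain a homothetic copy of the mesh inside two rings. By Lemma~\ref{lem:slide} we may shrink the copy toward $c$, and slide the cycle between the rings along the rays from $c$ onto a fixed small circle. The outer rings of the two meshes now coincide. The cycle on the circle bounds a strictly convex polygon $P$, and from now on we work inside $P$.

For a topological mesh $T$ of the disk, let $T^+$ denote $T$ surrounded by one ring of quads. Its graph is $3$-connected, so by Proposition~\ref{prop:tutte} it has a {\em drawing} as a geometric mesh of $P$. In any drawing, each interior vertex is a convex combination of its neighbors with positive weights. Interpolating these weights, as in~\cite{FG}, gives a continuous motion between any two drawings. By Lemma~\ref{lem:slide}, all drawings of $T^+$ are thus connected by flips. By Proposition~\ref{prop:bee}, it remains to connect some drawing of $T_1^+$ to some drawing of $T_2^+$ when $T_1$ and $T_2$ differ by one topological flip.

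Let $D$ be the flipped disk. Its boundary is a cycle in the graph of the cube that defines the flip. Call an edge outside $D$ a {\em chord} if it joins two vertices of $\partial D$ that are antipodal in this cube. We can remove a chord $xy$ from any drawing by three flips. First apply one-to-five flips to its two quads, using homothetic copies about points near the midpoint of $xy$. The two trapezoids along $xy$ then form a strictly convex hexagon, and a two-to-four flip removes $xy$. These flips take place outside $D$ and add no edge between old vertices. They also preserve the property that each quad meets $\partial P$ in at most a vertex or an edge, so what we said about drawings still applies. Treating both meshes alike, we may assume that there are no chords.

Now erase the interior of $D$, making it a single face, disjoint from the outer face. Suppose a quad $f$ outside $D$ contains two vertices $x,y$ of $\partial D$. If they were antipodal, they would have opposite colors in the bipartite graph of the mesh, so $xy$ would be an edge of $f$, and hence a chord. They therefore lie on a common face of the cube. That face is a quad of one of our two meshes, so it meets $f$ in the edge $xy$, which lies on $\partial D$. As there are no triangles, $f$ meets $D$ in at most a vertex or an edge. The graph is therefore $3$-connected, and Proposition~\ref{prop:tutte} draws it with $D$ strictly convex.

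Finally, either side of a flip can be drawn in any strictly convex polygon with the right number of vertices. One quad, two quads, or a strip of three need only diagonals. For five quads, use a homothetic copy. For three quads around a vertex, place that vertex inside the triangle formed by its neighbors. For four quads, each of the two interior vertices has two boundary neighbors; place them, in order, on the segment joining the midpoints of these two pairs. The two resulting drawings differ by a geometric flip.
\end{proof}

Now let $P$ be a polygon with $h$ holes. For $j=1,\dots,h$, fix a curve $\gamma_j$ in $P$ from a vertex of the outer boundary to a vertex of the $j$th hole. For a mesh $M$, let $p_0(M)$ be its parity, and let $p_j(M)$ be the length modulo two of an edge path homotopic to $\gamma_j$. Since every cell has four sides, the choice of path does not matter. Flips preserve $p_0$, and they preserve $p_j$ because the path can be routed around the flipped disk. These are equivalent to the invariants that Funar~\cite{Fun} used for topological meshes.

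\begin{theorem}\label{thm:quad}
Let $P$ be a polygon with $h$ holes and an even number of edges in total. Two geometric quad meshes of $P$ are connected by geometric flips if and only if they have the same vector $(p_0,\dots,p_h)$, and every vector in $\Z_2^{h+1}$ occurs. Thus the geometric flip graph has exactly $2^{h+1}$ components.
\end{theorem}

\begin{proof}
All cochains in this proof have coefficients in $\Z_2$. Let $C$ be a triangulation of $P$ with no new boundary vertices. A mesh {\em refines} $C$ if each edge of $C$ is a union of mesh edges. The numbers of these mesh edges, modulo two, form a cocycle on $C$ that equals $1$ on every boundary edge. Conversely, given such a cocycle, we can bisect the edges on which it vanishes and apply Lemma~\ref{lem:fill} to each triangle, obtaining a mesh of either parity. Such a cocycle exists because $P$ has an even number of edges. The curves $\gamma_j$ form a basis of $H_1(P,\partial P;\Z_2)$, so by adding a relative cocycle we can prescribe $p_1,\dots,p_h$. Hence every vector occurs.

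Suppose $M$ and $M'$ have the same vector. Their overlay has convex cells and no new boundary vertices; let $C$ be obtained by triangulating each of these cells from an interior point. By Lemma~\ref{lem:star}, flips can {\em remesh} any star-shaped union of quads in any way that keeps its boundary and its parity. Below, we specify only how certain segments are to be subdivided. These segments cut the remeshed region into convex pieces with even boundaries, which we fill by Lemma~\ref{lem:fill}, choosing the parity of the last piece to make the total correct.

First we make $M$ refine $C$. For each interior edge $e$ of the original mesh, the two original quads on $e$ form a region that is star-shaped about the midpoint of $e$. Remesh it so that $e$ acquires an even number of new vertices, including all vertices of $C$ inside $e$. Then remesh each original quad to refine $C$. This is possible because the parities along its boundary have even sum, and so extend to a cocycle on the part of $C$ within it. Treat $M'$ in the same way.

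The cocycles of the two meshes now agree on $\partial P$ and on each $\gamma_j$. Their difference is therefore the coboundary of a set of interior vertices of $C$. For each such vertex, remesh its star in $M$ so as to change the parity of every edge of $C$ incident to it. The cocycles are now equal. Next, for each interior edge of $C$, remesh its two triangles in $M$ so that the edge is subdivided exactly as in $M'$.

Finally, take a spanning tree of the dual graph of $C$, and delete its leaves one by one. When deleting a leaf, remesh that triangle together with its neighbor in the tree, keeping the subdivision of their common edge, so that the leaf triangle is meshed as in $M'$. The meshes then agree outside a single triangle. They have equal parity, so one more remeshing makes them equal.
\end{proof}

A polygon with an odd number of edges has no quad mesh, so the theorem covers all cases. Because of the continuity argument in Lemma~\ref{lem:slide}, the proof gives no bound on the number of flips.

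\begin{open}
Is the geometric flip distance between two quad meshes in the same component bounded by a polynomial in their sizes?
\end{open}

\section{Mirrors}\label{sec:mirrors}

We turn to three dimensions. A {\em frustum} is a hex in which the four edges joining two opposite faces, the {\em ends}, lie on concurrent or parallel lines. We call a quad surface mesh {\em fillable} if the region it bounds has a mesh consisting of frusta. Fillability is preserved by projective transformations that send no point of the region to infinity, and these are the only ones we use.

Every frustum is projectively equivalent to a right prism over one of its ends. Indeed, let $\alpha$ and $\beta$ be linear forms in homogeneous coordinates that vanish on the two ends and are positive inside. They have opposite signs at the point of concurrency, so we may scale them so that $\alpha+\beta$ vanishes there. The plane $\alpha+\beta=0$ misses the frustum, and sending it to infinity makes the ends parallel and the four edges parallel.

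\begin{lemma}\label{lem:cone}
Suppose two quad surface meshes bound regions that are star-shaped about a point $c$, and their quads span the same cones from $c$. If one is fillable, so is the other.
\end{lemma}

\begin{proof}
Shrink the fillable one toward $c$ until it lies strictly inside the other. The part of each cone between the two surfaces is a frustum.
\end{proof}

Using this lemma with two different centers, we can fill the space between a surface and its Schlegel diagram. A point is {\em beyond} a facet of a convex polytope if it lies strictly outside that facet's plane and strictly inside the planes of all other facets.

\begin{lemma}\label{lem:schlegel}
Let $X$ be a convex polytope, and let $o$ be a point beyond its facet $F$. Let $R$ be a quad mesh of the union of the other facets, and let $K$ be the projection of $R$ from $o$ onto $F$. Then $R\cup K$ is fillable.
\end{lemma}

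\begin{proof}
Choose $c$ in the interior of $X$. The segment $co$ crosses $F$ at a relative interior point $f$. On its line, choose $p^-$ strictly between $c$ and $f$, and choose $p^+$ slightly past $o$, still beyond $F$. Let $K^\pm$ be the copy of $K$ under a homothety with center $p^\pm$ and small positive ratio $\lambda^\pm$. Let $B^\pm$ be the convex hull of $K$ and $K^\pm$. Its boundary consists of $K$, $K^\pm$, and a ring $A^\pm$ of trapezoids, one for each boundary edge of $K$. This boundary is filled by a single layer of frusta, one for each quad of $K$.

Projection from $c$ onto $F$ takes $K^\pm$ to a homothetic copy of $K$ about $f$, whose ratio varies continuously with $\lambda^\pm$ and tends to zero with it. Choose $\lambda^+$ and $\lambda^-$ so that these two ratios are equal, and so small that $o$ is interior to $B^+$. Put $S^\pm=R\cup A^\pm\cup K^\pm$.

The surface $S^+$ bounds the convex polytope $X\cup B^+$, and its quads span the same cones from $o$ as those of $\partial B^+$. By Lemma~\ref{lem:cone}, $S^+$ is fillable. The surface $S^-$ bounds the closure of $X\setminus B^-$, and its quads span the same cones from $c$ as those of $S^+$. By Lemma~\ref{lem:cone} again, $S^-$ is fillable. Adding the layer in $B^-$ completes a mesh of $X$.
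\end{proof}

The idea of filling a mirror-symmetric surface comes from the Hexhoop of Yamakawa and Shimada~\cite{YS}, as generalized by Schwartz and Ziegler~\cite{SZ}. We need a version that requires no convex lifting of the boundary mesh.

\begin{lemma}\label{lem:mirror}
Suppose a quad mesh of the boundary of a convex polytope is invariant under reflection in a plane that meets the relative interior of no quad. Then it is fillable.
\end{lemma}

\begin{proof}
The plane cuts the polytope into two halves with a common facet $F$, whose boundary is a cycle of mesh edges. Apply Lemma~\ref{lem:schlegel} to one half, and reflect the result. The two meshes agree on $F$.
\end{proof}

If the boundary has $n$ quads, this construction uses $O(n)$ frusta.

General hexes have no symmetry, but triangles and tetrahedra have a great deal. A {\em marked triangle} $abc$ has an apex $a$ and a mark $m$ in the interior of its base $bc$. Choose homogeneous coordinate vectors with $m=b+c$. The linear map that fixes $a$ and swaps $b$ with $c$ is a projective reflection of the triangle in the axis $am$. A quad mesh of the triangle is {\em symmetric} if its boundary vertices are $a,b,m,c$, the axis is a union of its edges, and it is invariant under this reflection. This notion is projectively invariant. Every marked triangle has a symmetric mesh with ten quads: bisect $am$, mesh $abm$ with five quads as in Lemma~\ref{lem:fill}, and reflect.

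\begin{lemma}\label{lem:tet}
Mark a point inside each of the edges $ab$ and $cd$ of a tetrahedron $abcd$, so that all four faces become marked triangles. If each face is given an arbitrary symmetric mesh, the resulting surface is fillable.
\end{lemma}

\begin{proof}
After a projective transformation, the tetrahedron is regular and the marks are midpoints. Let $\sigma$ be the reflection that swaps $a$ and $b$, and let $\tau$ be the one that swaps $c$ and $d$. Place a half-size copy of the tetrahedron concentrically inside it. On the inner faces $abc$, $abd$, and $acd$, use copies of the given meshes, and join them to the outer faces by layers of frusta. On the inner face $bcd$, use the image under $\sigma$ of the mesh on the inner face $acd$; this is again a symmetric mesh.

Two convex regions remain. Lemma~\ref{lem:mirror} applies to the inner tetrahedron with the reflection $\sigma$. The other region lies between the inner and outer faces $bcd$, and is bounded by two symmetric meshes and four trapezoids. Lemma~\ref{lem:mirror} applies to it with the reflection $\tau$.
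\end{proof}

Symmetric meshes have an even number of quads, so they cannot replace a single boundary quad. They can, however, surround a pair of quads.

\begin{lemma}\label{lem:frustum}
Given a frustum, we can cut each side face into two quads by a segment separating the ends, cut each of these quads into two marked triangles whose common base is a diagonal, and give these triangles ten-quad symmetric meshes, in such a way that together with the two undivided ends they form a fillable surface.
\end{lemma}

\begin{proof}
We may assume the frustum is a right prism. Cut its sides at half its height. Make any choices of diagonals, marks, and symmetric meshes on the upper half, reflect them to the lower half, and apply Lemma~\ref{lem:mirror}.
\end{proof}

\section{Tubes and the Bicuboid}

Our plan for meshing a convex polytope is to connect its boundary quads in pairs by tubes of frusta, and to fill the remaining space with the tetrahedra of Lemma~\ref{lem:tet}. A {\em tube} is an embedded chain of frusta, glued end to end. Its edges that do not belong to ends of frusta form four paths, its {\em rails}. Recall that the vertices of a quad mesh of a sphere can be colored black and white so that adjacent vertices differ.

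\begin{lemma}\label{lem:tubes}
Let the boundary of a convex polytope $X$ be meshed by an even number of quads, with vertices colored in this way. Then the quads can be joined in pairs by tubes in $X$, each with $O(1)$ frusta, so that every rail joins two vertices of the same color. Each tube meets $\partial X$ only in its two end quads, and different tubes meet only on $\partial X$.
\end{lemma}

\begin{proof}
Let $X'$ be a half-size copy of $X$ about an interior point. For each quad $Q$, choose an apex $p$ in the relative interior of the copy of $Q$. The pyramids with these bases and apexes meet $X'$ only at their apexes, and meet each other only in their bases. The vectors from $p$ to the corners of $Q$ have positive multiples $v_1,\dots,v_4$, in cyclic order, satisfying $v_1+v_3=v_2+v_4=2w$ for some $w$. For small $\eps$, the points $p+\eps v_i$ form a parallelogram centered at $p+\eps w$. This parallelogram and $Q$ are the ends of a frustum, which will be the first or last frustum of a tube.

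Pair the quads arbitrarily. Join the paired apexes by disjoint simple polygonal paths through the interior of $X'$, leaving each apex in its direction $-w$. By general position, four segments per path suffice. Through each bend choose a plane that separates the two incident segments. Project the first parallelogram along the first segment onto the first of these planes, project the image along the second segment onto the next plane, and continue until reaching the plane of the last parallelogram. The regions swept out are prisms, and hence frusta. Consecutive frusta lie on opposite sides of their common end. For small $\eps$, the frusta have no other intersections in the interior of $X$.

It remains to make the final image equal to the last parallelogram. Taking centers as origins, the composite projection is a linear map $L$, independent of $\eps$. There are four linear maps that take the first parallelogram to the last and have the same orientation as $L$. They differ by cyclic shifts of the corners, so one of them, $L'$, respects the colors of the corresponding corners of the two quads. Choose the ratio between the values of $\eps$ at the two ends so that $L^{-1}L'$ has determinant one. Then $L^{-1}L'$ is a product of at most four shears $x\mapsto x-\phi(x)u$, where $\phi$ is linear and $\phi(u)=0$.

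Any shear can be inserted into a straight part of the path. Use coordinates $(x,z)\in\Real^2\times\Real$ in which the path runs up the $z$-axis. At the origin, bend into the direction $(u,1)$, using the plane $z=\phi(x)$. Then return to the axis by two further bends, using horizontal planes. The first bend changes the horizontal offset $x$ from the path to $x-\phi(x)u$, and the other two leave it unchanged. This detour can be arbitrarily small. We insert at most four detours in each path, changing $L$ to $L'$, and only then choose the parallelograms sufficiently small.
\end{proof}

We also need to triangulate a region without disturbing its boundary. Bern~\cite{Ber} studied this problem; a crude bound is enough for us.

\begin{lemma}\label{lem:tri}
A region bounded by an embedded closed surface of $n$ triangles has a triangulation with $O(n^3)$ tetrahedra that subdivides no boundary triangle or edge.
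\end{lemma}

\begin{proof}
On the inner side of each triangle erect a tetrahedron, so flat that these tetrahedra meet only in their bases. Along each boundary edge $e$, a wedge remains between two of them. Cross this wedge by a tiny three-segment path near the midpoint of $e$, and add the three tetrahedra spanned by $e$ and these segments. If the paths are small enough, all our tetrahedra lie in the region and have disjoint interiors, and the closure of the remainder meets the original boundary only at vertices. Cut this remainder into convex cells by the $O(n)$ face planes of the tetrahedra.

The region is now divided into convex pieces, which touch along convex polygons, and no new vertex lies on the original boundary. Subdivide the sides of each such polygon at all vertices lying on them. Triangulate each polygon from an interior point, and then each piece from an interior point.
\end{proof}

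\begin{lemma}\label{lem:convex}
Every mesh of the boundary of a convex polytope by an even number $n$ of quads is fillable, using $O(n^3)$ frusta.
\end{lemma}

\begin{proof}
Construct the tubes of Lemma~\ref{lem:tubes}, and fill each of their frusta by Lemma~\ref{lem:frustum}. The remaining region $Y$ is bounded by an embedded surface of $O(n)$ marked triangles, each carrying a symmetric mesh. Each frustum contributes two edges to each rail, so we can extend the coloring of the boundary vertices by alternating colors along the rails. The base of every marked triangle is then monochromatic, and its other two edges are not.

Triangulate $Y$ by Lemma~\ref{lem:tri}, and color the new vertices arbitrarily. Split every monochromatic tetrahedron into four, at an interior point of the opposite color. Each tetrahedron now has at most one monochromatic face, and no such face lies on $\partial Y$. Split every monochromatic triangle into three at an interior point of the opposite color, and split its two tetrahedra accordingly. Now every tetrahedron has two black and two white vertices, and so its monochromatic edges form an opposite pair.

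Mark a point on each monochromatic edge not yet marked, and give each interior triangle a ten-quad symmetric mesh. Lemma~\ref{lem:tet} fills each tetrahedron with $O(1)$ frusta.
\end{proof}

For a domain $\Omega$, let $t(\Omega)$ be the least number of tetrahedra in a triangulation whose boundary is obtained by cutting each boundary quad along a diagonal. This number is finite by Lemma~\ref{lem:tri}. The equivalence of conditions 2 and 3 below, and the corresponding size bound for topological meshes, are due to Erickson~\cite{Eri}. We follow him in using homology modulo two on a triangulation.

\begin{theorem}\label{thm:hex}
For a domain $\Omega$ bounded by a quad surface mesh $S$, the following are equivalent.
\begin{enumerate}
\item $\Omega$ has a geometric hex mesh.
\item $\Omega$ has a topological hex mesh.
\item $S$ has an even number of quads, and every set of edges of $S$ that forms a null-homologous cycle in $\Omega$, with $\Z_2$ coefficients, has even size.
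\end{enumerate}
When they hold, $\Omega$ has a geometric mesh consisting of $O(t(\Omega))$ frusta. Every geometric hex mesh of $\Omega$ has at least $t(\Omega)/12$ cells.
\end{theorem}

\begin{proof}
Clearly 1 implies 2. Also 2 implies 3, because a hex has an even number of faces and any sum of boundaries of quads has an even number of edges. For the lower bound, cut every quad of a geometric mesh along a diagonal and triangulate each hex from an interior point.

Assume 3, and take a triangulation with $t(\Omega)$ tetrahedra. Subdivide each boundary diagonal at its midpoint, splitting the tetrahedra that contain it, and then push these midpoints slightly into $\Omega$. This opens a pyramid over each quad of $S$. We obtain a face-to-face subdivision of $\Omega$ into $O(t(\Omega))$ tetrahedra and pyramids, with boundary $S$.

The cochain equal to $1$ on every edge of $S$ is a cocycle. By 3, it vanishes on the kernel of $H_1(S;\Z_2)\to H_1(\Omega;\Z_2)$, so its class is the restriction of a class on $\Omega$. After adjusting by a coboundary, we have a cocycle on our subdivision that equals $1$ on every edge of $S$. Bisect the edges on which it vanishes. Every triangle now has four or six boundary edges.

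The number of pyramids is even. Pair them, join each pair by a path in the dual graph, and let $J$ be the set of triangles crossed an odd number of times. Each pyramid has an odd number of faces in $J$, and each tetrahedron an even number. By Lemma~\ref{lem:fill}, give every triangle a mesh of bounded size, odd exactly when the triangle is in $J$. Each cell is now a convex polytope bounded by an even number of quads, and this number is $O(1)$. Fill each cell by Lemma~\ref{lem:convex}.
\end{proof}

A {\em warped bicuboid}~\cite{BEE} is a domain whose ten boundary quads are arranged like those of two cubes glued along a face, but whose four middle vertices are not coplanar. The following answers the first question in Open Problem~2 of~\cite{BEE}.

\begin{corollary}
A ball bounded by an even number of quads has a geometric hex mesh. In particular, every warped bicuboid has one.
\end{corollary}

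\section{Disconnectivity}

Theorem~\ref{thm:hex} meshes every hex using only frusta. We now show that flips cannot, in general, do the same. Our obstruction lies in $\Real\wedge_\Q\Real$, the exterior square of $\Real$ as a rational vector space. It resembles Dehn's invariant, and the device of wedging logarithms of determinants is borrowed from the theory of the dilogarithm; see~\cite{Gon}.

Let $H$ be a hex. For each face choose a nonzero affine function that vanishes on it, and regard this function as a vector in $\Real^4$. An edge $e$ meets exactly four faces: two contain it, and two touch its ends. Their vectors are independent, since three of the planes meet only at an endpoint of $e$, which is not on the fourth. Let $\ell(e)$ be the logarithm of the absolute value of their determinant, and define
\[
\Delta(H)=\sum_{f}\ \sum_{(e,e')}\ \ell(e)\wedge\ell(e').
\]
Here $f$ runs over the six faces, and $(e,e')$ runs over the four pairs of consecutive edges of $f$, in counterclockwise order as seen from outside $H$.

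\begin{lemma}\label{lem:delta}
The value $\Delta(H)$ does not depend on the choice of affine functions. It is preserved by projective transformations that preserve the orientation of $H$, and negated by those that reverse it. It vanishes for every frustum.
\end{lemma}

\begin{proof}
Suppose we add $\lambda$ to $\ell$ on some set of edges. For each edge $e$ in the set and each face $f$ containing it, the sum changes by $\lambda\wedge(\ell(e^+)-\ell(e^-))$, where $e^+$ and $e^-$ follow and precede $e$ on $f$. If the set contains all edges, these terms cancel within each face. If it consists of the edges of one face $g$, the terms from $g$ cancel, and in the remaining terms each of the four edges leaving $g$ occurs once with each sign. In both cases $\Delta$ is unchanged.

Rescaling the function of one face adds a constant to $\ell$ on all edges except those of the opposite face, which is a combination of these two cases. A projective transformation multiplies all six vectors by one matrix, and so adds a constant to $\ell$ on all edges. Reversing orientation reverses every pair $(e,e')$. Finally, a frustum is projectively a right prism, which has a mirror symmetry. So $\Delta=-\Delta$ for a frustum, and $\Delta=0$.
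\end{proof}

For a hex mesh $M$, let $\Delta(M)$ be the sum of $\Delta(H)$ over its cells. To compare the two sides of a flip, we lift them to four dimensions. Such a lift is used for one type of flip in~\cite{BEE}, and the argument that it always exists is essentially the consistency theorem for lattices of planar quadrilaterals~\cite{DS}.

\begin{lemma}\label{lem:lift}
Consider the eight hexes, old and new, of a geometric flip, indexed by the facets of the $4$-cube. There are affine functions $h_P$ on $\Real^3$, one for each facet $P$, such that whenever $P$ and $R$ are adjacent, $h_P-h_R$ is nonzero and vanishes on the common face of their hexes.
\end{lemma}

\begin{proof}
Label the sixteen vertices $x_I$, for $I\subseteq\{1,2,3,4\}$. Let $P_i$ be the facet with $i\notin I$, and let $P_i'$ be the opposite facet. We construct heights for the vertices that are affine on every hex.

Give $x_4$ height $1$, and give $x_\emptyset,x_1,x_2,x_3$ height $0$. Let $h_{P_i}$ interpolate the heights of $x_\emptyset$ and its three neighbors in $P_i$, which are affinely independent. Any two of these functions agree at three vertices of their common face, and hence on all of it, since it is flat. They therefore define consistent heights at all vertices except $x_{1234}$. Let $h_{P_i'}$ interpolate the heights of $x_i$ and its three neighbors in $P_i'$. For $j\ne i$, it agrees with $h_{P_j}$ at three vertices of their common face, and hence on all of it. So it gives the correct height to every vertex of $P_i'$ other than $x_{1234}$. It follows that $h_{P_i'}$ and $h_{P_j'}$ also agree at three vertices of their common face, and hence on all of it.

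Suppose $h_P=h_R$ for some adjacent $P$ and $R$. For each facet $T$ adjacent to both, $h_T-h_P$ vanishes on two different faces of the hex $T$, so $h_T=h_P$. Repeating this argument shows that all eight functions are equal. But $h_{P_4}=0$ and $h_{P_1}\ne0$.
\end{proof}

\begin{lemma}\label{lem:inv}
Geometric flips preserve $\Delta(M)$.
\end{lemma}

\begin{proof}
Assign to each facet $P$ of the $4$-cube the vector $(1,h_P)\in\Real^5$, with $h_P$ as in Lemma~\ref{lem:lift}. An edge $e$ of the $4$-cube meets exactly five facets: three contain it, and two touch its ends. Let $d(e)$ be the absolute value of the determinant of their vectors.

To compute $\Delta$ for the hex $P$, use the function $h_R-h_P$ for its face $P\cap R$. If $e$ is an edge of $P$, subtracting the row of $P$ from the other four rows shows that $\ell(e)=\log d(e)$. Thus all three hexes containing $e$ assign it the same value.

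Each two-dimensional face of the $4$-cube belongs to two hexes. If both are old or both are new, they lie on opposite sides of the face, and its contributions to their values of $\Delta$ are opposite. If one is old and one is new, the face is on the boundary of the flipped region, the hexes lie on the same side of it, and its contributions are equal. Hence the old and new hexes have the same total.
\end{proof}

\begin{theorem}\label{thm:many}
If a domain has a hex mesh, then its geometric flip graph has continuum many components.
\end{theorem}

\begin{proof}
Fix a small cube in the interior of the domain $\Omega$. Any small perturbation of its six affine functions defines a hex $H$ in the interior of $\Omega$. The domain obtained by removing the interior of $H$ satisfies condition 3 of Theorem~\ref{thm:hex}, because $\partial H$ has six quads and all its cycles are even and null-homologous in $\Omega$. Mesh this domain with frusta, and add $H$. By Lemma~\ref{lem:delta}, the resulting mesh $M_H$ of $\Omega$ has $\Delta(M_H)=\Delta(H)$.

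Partition a transcendence basis of $\Real$ over $\Q$ into continuum many sets of size $24$. After multiplying its members by suitable nonzero rationals, each set gives the coefficients of one such perturbation. The determinants belonging to all the edges of all these hexes are irreducible polynomials in the basis elements, and no two are proportional. The corresponding numbers $\ell(e)$ are therefore linearly independent over $\Q$. In the formula for $\Delta(H)$, each unordered pair of adjacent edges occurs exactly once, so there is no cancellation, and the values $\Delta(H)$ are all distinct. By Lemma~\ref{lem:inv}, the meshes $M_H$ lie in different components. There are no more than continuum many components, since a mesh is specified by finitely many real numbers.
\end{proof}

There are only countably many combinatorial types of mesh. So even a cube has two meshes $M$ and $M'$ that are isomorphic by a map fixing the boundary, but have $\Delta(M)\ne\Delta(M')$ and cannot be flipped into each other. This also shows that Theorem~\ref{thm:hex} does not extend to the next dimension.

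\begin{corollary}
Some subdivision of the boundary of the $4$-cube into hexes extends to a topological cubical mesh of the $4$-cube, but not to a mesh by convex combinatorial $4$-cubes.
\end{corollary}

\begin{proof}
Place $M$ and $M'$ on two opposite facets, and leave the other six facets undivided. The product $M\times[0,1]$ is a topological extension. For a convex combinatorial $4$-cube, the sum of $\Delta$ over its facets, oriented as its boundary, is zero. This follows as in Lemma~\ref{lem:inv}, using the affine functions of the facets as the vectors in $\Real^5$: restricting these functions to one facet multiplies all the relevant determinants by one constant. Summing over the cells of a geometric extension, the interior hexes would cancel and the six undivided facets would contribute zero, giving $\Delta(M)=\Delta(M')$.
\end{proof}

\begin{open}
Which invariants, besides $\Delta$ and the topological ones, are needed to decide whether two geometric hex meshes are connected by flips?
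\end{open}

\section{Conclusions}

We have shown that requiring convex, flat-faced cells changes neither the flip classes of planar quad meshes nor the conditions for a hex mesh to exist. It does change the flip classes of hex meshes, and the conditions for existence in four dimensions. We have not bounded the length of geometric flip sequences in the plane or given a complete invariant in three dimensions. Our hex meshes have optimal size up to a constant factor, but the constant is large and the cells can be very thin, so finding a small flat-faced mesh of the bicuboid remains a natural challenge.

\end{document}
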